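\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\def\C{\mathcal{C}}
\def\U{\mathcal{U}}
\def\G{\mathcal{G}}
\def\Re{\mathbf{R}}
\def\ep{\varepsilon}
\def\al{\alpha}
\def\la{\lambda}
\def\ta{\theta}
\def\W{\Omega}
\def\one{\mathbf{1}}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\supp}{supp}
\newcommand{\df}[1]{\textit{#1}}

\begin{document}

\title[Strategy-proof pseudo-markets]{Strategy-proof Pseudo-markets under Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when resources can be allocated efficiently, fairly and in a strategy-proof way, under constraints and without money. For anonymous linear constraints we give a complete answer, for every number of agents. Such a mechanism exists if and only if the constraints do not cross, meaning that they can be written so that no bundle violates two of them. In that case the pseudo-market is group strategy-proof, and it is the only solution. When constraints cross there is no solution, but the pseudo-market is still singled out: if preferences are diverse, every efficient and envy-free random assignment is close to a pseudo-market equilibrium.
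\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study incentives in assignment problems with constraints and without transfers. \citet{HZ} (HZ) proposed to solve assignment problems by letting agents buy probability shares with equal budgets of artificial money. \citet{EMZ} (EMZ) extended the proposal to general constraints by putting a price on each constraint. Their equilibria are efficient, and they are envy-free when the constraints are anonymous. EMZ leave incentives aside. But prices are computed from reported preferences, and an agent may gain by moving them. A designer will want to know if this is a defect of the pseudo-market that some other mechanism avoids.

Two classical results point in opposite directions. \citet{Zhou} proved Gale's conjecture: when $N\ge3$ agents are assigned $N$ objects, no mechanism is efficient, strategy-proof and treats equals equally. \citet{Sprumont} showed that the three properties are compatible when one good is divided among agents with single-peaked preferences. Each result concerns one particular feasible set.

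We find the boundary between the two, over all anonymous linear constraints. Say that the constraints \df{do not cross} if they can be written as a list of inequalities, no two of which are violated by the same bundle. Our main theorem says that an efficient, strategy-proof mechanism that treats equals equally exists if and only if the constraints do not cross. When they do not, the pseudo-market is such a mechanism, no coalition can manipulate it, and there is no other. So whenever the three properties can be had at all, they are had by pricing constraints. The theorem holds for every $N\geq 2$, both for expected utility over finitely many outcomes and for concave utility over an arbitrary polytope. It assumes neither continuity nor non-bossiness of the mechanism.

The idea is to count prices. If constraints do not cross, a single price is active at any profile. The exchange rates among goods are then fixed by the active constraint, and the market only has to find the level of the common budget. An agent cannot raise that level to her advantage. If two constraints cross, the market must also discover their relative price. We magnify the economy around a profile at which all agents agree. There, small differences in tastes are paid for in units of the common utility, which acts as money. Any solution turns, in the limit, into a Groves mechanism with a balanced budget. Such mechanisms sometimes exist, so the argument cannot stop here. We show that crossing always produces a limit economy in which they do not.

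Most constraints of practical interest cross, and one must then settle for approximate incentives in large markets, where the role of strategy-proofness is played by envy-freeness. Our second theorem shows that the pseudo-market is again the only candidate. If every utility vector is within $\delta$ of the utility of some agent, then every efficient and envy-free assignment is within $O(\sqrt\delta)$, in utility, of an equilibrium with equal budgets.

\subsection{Motivation}

\subsubsection{Assigning students to schools.} Schools have many seats, and one might hope that Zhou's theorem is an artifact of unit capacities. It is not. A solution exists exactly when every two schools together can seat all students (Section~\ref{sec:capacities}).

\subsubsection{Sharing a budget.} An agency offers treatments with different costs, subject to a bound on expected spending. There is one constraint, so the pseudo-market is the unique solution, for any number of treatments. It makes real use of cardinal preferences (Section~\ref{sec:budget}).

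\subsubsection{Assigning bundles.} When bundles must be feasible in every realization, the constraints need not be anonymous in our sense. The impossibility part of our argument still applies (Section~\ref{sec:expost}).

\subsection{Related literature} The closest results are those of \citet{Zhou} and \citet{ChoThomson} on the negative side, \citet{Sprumont}, \citet{Ching} and \citet{ManiquetSprumont} on the positive side, and \citet{AshlagiShi} for large markets. Section~\ref{sec:literature} compares them with ours and identifies the ideas that we borrow.

\section{The model}\label{sec:model}

\subsection{Notational conventions} We write $\Delta(O)$ for the set of lotteries over a finite set $O$, and $\ri X$ for the relative interior of a convex set $X$. The \df{support} of a set of lotteries consists of the outcomes to which some lottery in the set gives positive probability. A polytope counts as a face of itself. A linear function \df{exposes} a face if the face is its set of maximizers. The average of $x=(x_1,\dots,x_N)$ is $\bar x=\frac1N\sum_ix_i$.

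\subsection{The economy} There is a set $I=\{1,\dots,N\}$ of agents, with $N\ge2$. Each consumes a bundle in a polytope $X$, the \df{consumption space}, and has a utility function in a domain $\U$. We consider two domains.
\begin{itemize}
\item In the \df{expected-utility domain}, $X=\Delta(O)$ and $\U$ consists of all functions $z\mapsto u\cdot z$ with $u\in\Re^O$. This is the setting of HZ. An outcome in $O$ may be an object, a bundle of objects, or an outside option.
\item In the \df{concave domain}, $X$ is any polytope and $\U$ consists of all continuous concave functions on $X$.
\end{itemize}

\subsection{Constraints} Constraints are given by a nonempty polytope $Y\subseteq X$. The set of \df{feasible} assignments is
\[
\C=\{x\in X^N:\bar x\in Y\}.
\]
These are the \df{anonymous} constraints: in the language of EMZ, all agents are of equal type. They include supply constraints, regional ceilings and floors, and budgets. We assume that $Y$ meets $\ri X$. This can always be arranged by replacing $X$ with its smallest face containing $Y$. For lotteries it means deleting the outcomes that can never be assigned.

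A \df{representation} of the constraints is a finite set $\W$ of affine functions with
\[
Y=\{z\in X:\al(z)\le0\text{ for all }\al\in\W\}.
\]
The constraints \df{do not cross} if there is a representation such that no $z\in X$ has $\al(z)>0$ for two different $\al\in\W$. Otherwise they \df{cross}.

\subsection{Normative properties} Fix a profile $u\in\U^N$. An assignment $x\in\C$ is \df{efficient} if no assignment in $\C$ makes every agent weakly better off and some agent strictly better off. It is \df{weakly efficient} if none makes every agent strictly better off. It \df{treats equals equally} if $u_i=u_j$ implies $u_i(x_i)=u_i(x_j)$. It \df{guarantees fair shares} if $u_i(x_i)\ge u_i(z)$ for every $i$ and every $z$ with $(z,\dots,z)\in\C$. It is \df{$\ep$-envy-free} if $u_i(x_i)\ge u_i(x_j)-\ep$ for all $i$ and $j$.

A \df{mechanism} is a function $f:\U^N\to\C$. It has one of these properties if $f(u)$ has it for all $u$. It is \df{strategy-proof} if $u_i(f_i(u))\ge u_i(f_i(u_i',u_{-i}))$ for all $u$, $i$ and $u_i'$. It is \df{group strategy-proof} if no coalition can misreport so that all its members are weakly better off and one is strictly better off.

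\subsection{Equilibrium} A \df{pseudo-market equilibrium} consists of $x\in\C$, an affine \df{price} function $p$, and a common budget $B$, such that
\begin{enumerate}
\item $p\le0$ on $Y$, and $p(\bar x)=0$;
\item each $x_i$ maximizes $u_i$ on $\{z\in X:p(z)\le B\}$, and has the least price among the maximizers.
\end{enumerate}
A \df{pseudo-market mechanism} selects an equilibrium assignment at every profile.

\begin{remark}
EMZ attach a price $p_c\ge0$ to each constraint $a^c\cdot\bar x\le b^c$ and give each agent one unit of income. Setting $p(z)=\sum_cp_c(a^c\cdot z-b^c)$ and $B=1-\sum_cp_cb^c$ turns their equilibria with the cheapest-bundle property into ours. Condition (1) is complementary slackness. The free budget is as in \citet{MasColell}, and it lets us do without monotone utilities.
\end{remark}

Equilibria treat equals equally because the budget set is common. They guarantee fair shares because $B\ge p(\bar x)=0$, so the budget set contains $Y$. They are efficient by the usual argument: a Pareto improvement would cost weakly more for every agent and strictly more for one, and so its average would have a positive price.

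\section{Main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $N\ge2$, and let $\U$ be the expected-utility domain or the concave domain. The following statements are equivalent.
\begin{enumerate}
\item[(a)] The constraints do not cross.
\item[(b)] Every face of $Y$ that meets $\ri X$ has dimension at least $\dim X-1$.
\item[(c)] Some mechanism is strategy-proof, weakly efficient, and treats equals equally.
\item[(d)] Some mechanism is strategy-proof, weakly efficient, and guarantees fair shares.
\item[(e)] Pseudo-market mechanisms exist, and all of them are group strategy-proof.
\end{enumerate}
When these statements hold, a mechanism is strategy-proof, efficient and treats equals equally if and only if it is a pseudo-market mechanism. All such mechanisms give each agent the same utility at each profile.
\end{theorem}

The proof is in Section~\ref{sec:proofmain}. Statement (b) is the convenient test. It fails when two independent constraints can bind together at an interior bundle. It does not involve $N$, so replicating a market never removes the impossibility. Nor is the impossibility driven by indifferences or by conflicting rankings. In the expected-utility domain, the proof uses only utilities that share one strict ranking of the outcomes.

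When the constraints do not cross, the equilibrium is explicit. If all agents can be given a favorite bundle, they are. Otherwise their favorites violate a single constraint $\al$. Let $t_i$ be the least value of $\al$ on the favorite bundles of agent $i$. The price is $\al$, and the budget solves
\begin{equation}\label{eq:budget}
\sum_{i\in I}\min\{t_i,B\}=0.
\end{equation}
Spending is thus divided by Sprumont's uniform rule, and each agent uses her share as she likes.

\section{Application: Discrete allocation under constraints}\label{sec:applications}

Except in Example~\ref{ex:median}, this section uses the expected-utility domain.

\subsection{Capacities and floors}\label{sec:capacities}

\begin{corollary}\label{cor:capacities}
Let each object $o$ have capacity $q_o\ge1$, with $\sum_oq_o\ge N$. A strategy-proof, efficient mechanism that treats equals equally exists if and only if $q_a+q_b\ge N$ for all distinct objects $a$ and $b$.
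\end{corollary}

\begin{proof}
Here $Y=\{y\in\Delta(O):Ny_o\le q_o\text{ for all }o\}$. Under the stated condition no lottery violates two of these inequalities. If $q_a+q_b<N$, fill $a$ and $b$ and spread the remaining mass over the other objects in proportion to their capacities. This is a point of $Y\cap\ri\Delta(O)$ at which two independent constraints bind, so (b) fails.
\end{proof}

Zhou's theorem is the case $q_o=1$ and $|O|=N\ge3$. Floors are handled in the same way. Suppose that hospitals with ample capacity are partitioned into regions, each with a positive floor, and that the floors sum to at most $N$. With two regions, no lottery violates both floors. With three or more, two floors can bind at a lottery with full support. So a solution exists exactly when there are at most two regions.

\subsection{A common budget}\label{sec:budget}

\begin{example}
Treatments $a,b,c$ cost $3,1,0$, and expected spending on three agents may not exceed $3$. Utilities are
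\begin{center}
\begin{tabular}{c|ccc}
$i$&$a$&$b$&$c$\\\hline
$1$&$10$&$2$&$0$\\
$2$&$10$&$6$&$0$\\
$3$&$0$&$1$&$2$
\end{tabular}
\end{center}
Agent 3 spends nothing, so the others may spend $3/2$ each. Agent 1 buys the lottery $(1/2,0,1/2)$ and agent 2 buys $(1/4,3/4,0)$. They rank treatments in the same way, yet every strategy-proof, efficient mechanism that treats equals equally must give them these different lotteries.
\end{example}

\subsection{Constraints on realized assignments}\label{sec:expost}

Let $D\subseteq O^N$ be a nonempty set of feasible deterministic assignments that is invariant under permutations of the agents. Let $\C\subseteq\Delta(O)^N$ be its convex hull. This $\C$ need not be defined by a condition on $\bar x$. The \df{count vector} of a deterministic assignment lists how many agents receive each outcome.

\begin{proposition}\label{prop:expost}
Suppose that the convex hull of the count vectors of $D$ has a vertex with at least three positive entries. Then no strategy-proof and weakly efficient mechanism treats equals equally or guarantees fair shares.
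\end{proposition}

For example, let outcomes be arbitrary bundles of two or more distinct indivisible goods, and let $N\ge3$. Give one good to one agent, the other goods to a second agent, and nothing to the rest. The resulting count vector is a vertex, because it is the only one that maximizes the number of agents who hold one of the two nonempty bundles. So Proposition~\ref{prop:expost} applies.

\subsection{The scope of the theorem}\label{sec:scope}

We do not classify constraints that distinguish among agents, such as those of the roommates problem. Theorem~\ref{thm:main} does give a necessary condition when there are several types, as in controlled school choice. Suppose that a group $T$ of two or more agents enters the constraints only through its average lottery. When all other agents report constant utilities, an efficient, strategy-proof mechanism that treats equals in $T$ equally induces such a mechanism for $T$ alone. Hence the set of feasible averages of $T$ must satisfy (b), once the outcomes unavailable to $T$ are deleted.

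The domain also matters. On smaller domains, crossing constraints may admit a solution.

\begin{example}\label{ex:median}
Let $N=3$, $X=[0,1]^2$ and $Y=\{(1/2,1/2)\}$, so the constraints cross. Admit only the utilities $v_iz_1+z_2$ with $v_i>0$. Set the relative price of good 1 equal to the median $v_i$, breaking ties by index. The median agent consumes $(1/2,1/2)$, and the other two move to opposite ends of the budget line. This is an equilibrium. Each agent receives her best choice among not trading, selling at the lower of the other two values, and buying at the higher. So the mechanism is strategy-proof.
\end{example}

\section{Markets with diverse preferences}\label{sec:diverse}

When constraints cross, exact incentives are out of reach. An agent with little influence on the market can obtain roughly another agent's lottery by imitating her. Approximate incentive compatibility is therefore closely tied to envy-freeness \citep{Hammond,JacksonKremer,AzevedoBudish}. We now show that efficiency and envy-freeness lead back to the pseudo-market.

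Consider the expected-utility domain with $u_i\in[0,1]^O$. A profile is \df{$\delta$-diverse} if every point of $[0,1]^O$ is within $\delta$ of some $u_i$ in the maximum norm. Let $\sigma=\max_{y\in Y}\min_oy_o$, which is positive because $Y$ meets $\ri\Delta(O)$.

\begin{theorem}\label{thm:diverse}
Let $x$ be efficient and $\ep$-envy-free at a $\delta$-diverse profile. Then there are an affine price $p$, with $p\le0$ on $Y$ and $p(\bar x)=0$, and a budget $B$, such that every agent $i$ has $p(x_i)\le B$ and
\[
u_i\cdot x_i\ \ge\ \max\{u_i\cdot z:z\in\Delta(O),\ p(z)\le B\}-9\sqrt{(\delta+\ep)/\sigma}.
\]
\end{theorem}

Feasibility, complementary slackness and affordability hold exactly. The error is uniform over agents, and it does not depend on the number of constraints. If utilities are drawn independently from a distribution with full support, then $\delta\to0$ almost surely as $N$ grows. So, for fixed $Y$, every efficient mechanism with vanishing envy is asymptotically a pseudo-market, in the sense of Theorem~\ref{thm:diverse}.

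\section{Related Literature}\label{sec:literature}

The conflict between efficiency and incentives goes back to \citet{Hurwicz}. Impossibility theorems with equal treatment are known for particular feasible sets: one-to-one assignment \citep{Zhou}, and exchange economies with classical or linear preferences \citep{Serizawa,ChoThomson}. For economies with a common technology, \citet{ManiquetSprumont} characterize the solution when the technology is linear, and \citet{Leroux} obtains an impossibility for two agents when it is not. Theorem~\ref{thm:main} contains Zhou's theorem. It does not contain the others, which use smaller preference domains. What it adds is a necessary and sufficient condition over all anonymous polytopes, together with the identification of the solution.

The uniform rule is due to \citet{Sprumont}, and \citet{Ching} characterized it using equal treatment. It is well known that it can be read as an equilibrium with slack in the sense of \citet{MasColell}. The induction in our uniqueness proof is in the style of Ching's. We also have to deal with multidimensional bundles, with domains in which peaks take finitely many values, and with reports that change which constraint binds. \citet{Moulin} and \citet{Chen} study general convex constraints when each agent's consumption is one-dimensional.

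Our impossibility proof uses two ideas from mechanism design with money. Efficient strategy-proof mechanisms are Groves mechanisms \citep{GreenLaffont,Holmstrom}, and they can balance the budget only if an alternating sum of the welfare function vanishes \citep{Walker}. \citet{GMS} apply related auction techniques to quasilinear exchange economies. We derive the alternating-sum condition in a model without money, from a limit at unanimous profiles. The sum does vanish in some problems, such as queueing \citep{Suijs} and Example~\ref{ex:median}. Much of the proof consists of excluding such coincidences for every polytope and every $N$.

\citet{HMPY}, \citet{AzevedoBudish} and \citet{EEV} give conditions under which efficient and fair mechanisms are approximately incentive compatible in large markets. Theorem~\ref{thm:diverse} goes in the converse direction. That diversity forces equal incomes is an insight of \citet{Varian}, and \citet{AshlagiShi} prove it for the HZ model with a continuum of agents. \citet{MirallesPycia} show that, in large finite markets, efficient and envy-free assignments need not be equilibria with nearly equal incomes. Theorem~\ref{thm:diverse} shows that convergence does hold when it is measured in utility, at an explicit rate and under any anonymous constraints.

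\section{Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:expost}}\label{sec:proofmain}

We prove that (b) implies (a), that (a) implies (e) and the uniqueness statement, and that each of (c) and (d) implies (b). By the properties of equilibria noted in Section~\ref{sec:model}, (e) implies (c) and (d). Throughout, $d=\dim X$ and we identify the affine hull of $X$ with $\Re^d$.

\subsection{The geometry of crossing}

\begin{lemma}\label{lem:geometry}
Statement (b) implies (a).
\end{lemma}

\begin{proof}
Let $G$ be a face of $Y$ of dimension $d-1$ that meets $\ri X$, and let $H$ be its affine hull. We claim that $G=H\cap X$. Otherwise join a point of $G\cap\ri X$ to a point of $(H\cap X)\setminus G$. The last point of $G$ on this segment lies in $\ri X$ and in the relative boundary of $G$. It therefore lies in a face of dimension at most $d-2$, contrary to (b).

By (b), $\dim Y\ge d-1$. If $\dim Y=d-1$, the claim gives $Y=\{z\in X:\al(z)=0\}$ for an affine $\al$, and we take $\W=\{\al,-\al\}$. If $\dim Y=d$, let $\W$ contain one inequality for each facet of $Y$ that meets $\ri X$. The other facets lie in facets of $X$, so $\W$ is a representation. Suppose that $z\in X$ violates distinct $\al,\beta\in\W$. On the segment from an interior point of $Y$ to $z$, let $\al$ vanish at $z'$ and $\beta$ at $z''$. Both points lie in $\ri X$, and by the claim both lie in $Y$. Hence neither comes after the other, and $z'=z''$. This point lies in two facets, contrary to (b).
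\end{proof}

\subsection{Constraints that do not cross}

Assume (a). Fix a representation $\W$ as in the definition, and delete any member that is never violated on $X$. For distinct $\al,\beta\in\W$ we have $\min\{\al,\beta\}\le0$ on $X$. By the minimax theorem, some convex combination of $\al$ and $\beta$ is nonpositive on $X$. Both weights are positive, since each function is positive somewhere. Thus
\begin{equation}\label{eq:opposed}
\beta\le-c\,\al\ \text{ on }X,\quad\text{for some }c=c(\al,\beta)>0.
\end{equation}
In particular, a point of $X$ with $\al\ge0$ satisfies all the other constraints, and a point with $\al=0$ lies in $Y$.

Call the maximizers of $u_i$ on $X$ the \df{favorites} of $i$. The set of averages of favorites, one for each agent, is convex. If it meets $Y$, call the profile \df{free}. Otherwise it is covered by the disjoint open sets $\{z\in X:\al(z)>0\}$, so it lies in exactly one of them. We then say that $\al$ \df{binds}. Let $t_i$ be the least value of $\al$ on the favorites of $i$, attained at a favorite $z_i$. Then $\al$ binds if and only if $\sum_it_i>0$. Define
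\[
V_i(w)=\max\{u_i(z):z\in X,\ \al(z)=w\}.
\]
This function is concave, strictly increasing for $w\le t_i$, and nonincreasing for $w\ge t_i$.

\begin{lemma}\label{lem:efficient}
Let $x$ be efficient. At a free profile, every $x_i$ is a favorite. If $\al$ binds, the numbers $w_i=\al(x_i)$ satisfy $\sum_iw_i=0$, $u_i(x_i)=V_i(w_i)$ and $w_i\le t_i$.
\end{lemma}

\begin{proof}
The first assertion is immediate. Suppose that $\al$ binds, so that some $x_i$ is not a favorite. The average of $(z_1,\dots,z_N)$ satisfies every constraint except $\al$. If $\sum_iw_i<0$, a small step from $x$ towards $(z_1,\dots,z_N)$ is feasible and is a Pareto improvement. So $\sum_iw_i=0$. Every $x'\in X^N$ with $\sum_i\al(x_i')=0$ is feasible, so $u_i(x_i)=V_i(w_i)$. Since $\sum_it_i>0$, some $j$ has $w_j<t_j$. If $w_i>t_i$, lowering $w_i$ and raising $w_j$ by the same small amount would help $j$ without hurting $i$.
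\end{proof}

When $\al$ binds, equation~\eqref{eq:budget} has a unique solution $B$, and $0\le B<\max_it_i$. Call a feasible $x$ \df{uniform} if the profile is free and every $x_i$ is a favorite, or if $\al$ binds and
\[
\al(x_i)=\min\{t_i,B\},\qquad u_i(x_i)=V_i(\min\{t_i,B\})\qquad\text{for all }i.
\]
Uniform assignments exist at every profile, and all of them give the same utilities.

\begin{lemma}\label{lem:uniform}
The equilibrium assignments are exactly the uniform assignments.
\end{lemma}

\begin{proof}
A uniform assignment is supported by $p=0$ and a zero budget at a free profile, and by $p=\al$ and $B$ when $\al$ binds.

Conversely, let $(x,p,B')$ be an equilibrium. It is efficient, so Lemma~\ref{lem:efficient} applies and settles the free case. Suppose that $\al$ binds. Since $p\le0$ on $Y$, linear programming duality gives $\la_\beta\ge0$ with $p\le\sum_{\beta\in\W}\la_\beta\beta$ on $X$. By~\eqref{eq:opposed}, $p\le\kappa\al$ on $X$ for some real number $\kappa$. Both sides vanish at $\bar x$, so $p(x_i)=\kappa w_i$ for every $i$.

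Any agent $j$ with $w_j<t_j$ is not at a favorite. So she cannot afford $z_j$ and, by concavity, she exhausts her budget. Hence $\kappa t_j\ge p(z_j)>B'=\kappa w_j$. Such an agent exists, so $\kappa>0$. Therefore $w_i\le B'/\kappa$ for all $i$, with equality when $w_i<t_i$. This says that $w_i=\min\{t_i,B'/\kappa\}$, and $\sum_iw_i=0$ gives $B'/\kappa=B$.
\end{proof}

\begin{lemma}\label{lem:gsp}
Every mechanism that selects uniform assignments is group strategy-proof.
\end{lemma}

\begin{proof}
Suppose that coalition $S$ changes the profile from $u$ to $u'$ and the outcome from $x$ to $x'$, that no member loses, and that $k\in S$ gains. Then some $\al$ binds at $u$, and $t_k>B$. Let $w_i=\min\{t_i,B\}$. Since $V_i$ is strictly increasing up to $t_i$,
\[
\al(x_i')\ge w_i\ \text{ for all }i\in S,\qquad\al(x_k')>w_k=B.
\]
Feasibility of $x'$ then gives an agent $j\notin S$ with $\al(x_j')<w_j\le t_j$. She reported truthfully and is not at a favorite, so some $\beta$ binds at $u'$, with budget $B'$.

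If $\beta=\al$, then $B'=\al(x_j')<B<\al(x_k')$, which is impossible. If $\beta\ne\al$, use~\eqref{eq:opposed}. For $i\in S$ we have $\beta(x_i')\le-c\,\al(x_i')\le-c\,w_i$, with a strict inequality for $k$. For $i\notin S$, the value $\beta(x_i')$ is at most the value of $\beta$ at any favorite of $i$, so
\[
\beta(x_i')\le\beta(z_i)\le-c\,t_i\le-c\,w_i.
\]
Summing gives $\sum_i\beta(x_i')<0$. But this sum is zero, because $\beta$ binds at $u'$.
\end{proof}

Lemmas~\ref{lem:uniform} and~\ref{lem:gsp} prove (e). For uniqueness, note that $\al$ is itself a utility function in $\U$. If $\al$ binds at $u$, it also binds at $(\al,u_{-i})$.

\begin{lemma}\label{lem:cap}
Let $f$ be strategy-proof and efficient. If $\al$ binds at $u$, then
\[
\al(f_i(u))=\min\{t_i,\ \al(f_i(\al,u_{-i}))\}.
\]
\end{lemma}

\begin{proof}
Let $w=\al(f_i(u))$ and $\hat w=\al(f_i(\al,u_{-i}))$. Lemma~\ref{lem:efficient} gives $w\le t_i$, and strategy-proofness for the utility $\al$ gives $w\le\hat w$. It remains to show that $w\ge\hat w$ when $w<t_i$.

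For $s\ge0$, the utility $u^s=u_i+s\al$ has the indirect utility $V^s(r)=V_i(r)+sr$, which is strictly increasing up to a peak $t^s\ge t_i$. So $\al$ binds at $(u^s,u_{-i})$. Let $w(s)=\al(f_i(u^s,u_{-i}))$. By Lemma~\ref{lem:efficient}, $w(s)\le t^s$, and an agent with utility $u^s$ who reports $u^{s'}$ obtains $V^s(w(s'))$.

We cannot have $w(s)<w$, because $u^s$ would gain by reporting $u_i$. We cannot have $w<w(s)\le t_i$, because $u_i$ would gain by reporting $u^s$. So either $w(s)=w$ or $t_i<w(s)\le t^s$. Consequently
\[
\varphi(s)=V^s(w(s))-V^s(w)
\]
is zero in the first case, and at least $V_i(t_i)-V_i(w)>0$ in the second. By strategy-proofness, $V^s(w(s))=\sup_{s'}V^s(w(s'))$ is a supremum of affine functions of $s$ with bounded slopes. So $\varphi$ is continuous. As $\varphi(0)=0$, we conclude that $w(s)=w$ for all $s$.

Finally, $u^s$ does not gain by reporting $\al$, so $V_i(w)+sw\ge u_i(f_i(\al,u_{-i}))+s\hat w$. Letting $s\to\infty$ gives $w\ge\hat w$.
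\end{proof}

Now let $f$ be strategy-proof and efficient, and let it treat equals equally. Let $f^*$ select uniform assignments. By Lemma~\ref{lem:efficient}, it suffices to show that $\al(f_i(u))=\al(f_i^*(u))$ for all $i$ whenever $\al$ binds at $u$. We use induction on the number of agents with $u_i\ne\al$. For any such agent, the equality follows from Lemma~\ref{lem:cap}, applied to both mechanisms, and from the induction hypothesis at $(\al,u_{-i})$. The remaining agents have utility $\al$, so under each mechanism they receive a common value of $\al$. That value is determined by the condition that the values of $\al$ sum to zero. So $f$ selects uniform assignments, and uniqueness follows from Lemma~\ref{lem:uniform}.

\subsection{The limit at a unanimous profile}

In this subsection $\C\subseteq X^N$ may be any polytope that is invariant under permutations of the agents. Fix a linear function $u$. Let $F$ be the face of $\C$ that maximizes $\sum_iu\cdot x_i$, and let $Nv$ be the maximum. Set
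\[
F^0=\{x\in F:u\cdot x_i=v\text{ for all }i\},\qquad W(g)=\max_{x\in F^0}\sum_{i\in I}g_i(x_i),
\]
where $g=(g_1,\dots,g_N)\in\U^N$. Averaging a point of $F$ over all permutations shows that $F^0$ contains a point of the form $(y,\dots,y)$.

\begin{lemma}\label{lem:alternating}
Suppose that $F\ne F^0$, and that some strategy-proof and weakly efficient mechanism $f$ treats equals equally or guarantees fair shares. Let $g_i^0,g_i^1\in\U$ for each $i$. For $S\subseteq I$, let $g^S$ assign $g_i^1$ to each $i\in S$ and $g_i^0$ to each $i\notin S$. Then
\begin{equation}\label{eq:alternating}
\sum_{S\subseteq I}(-1)^{|S|}W(g^S)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\G$ be the countable set of rational convex combinations of $0$ and the functions $g_i^0,g_i^1$. After a common rescaling, all of them are bounded by $1$ in absolute value. For $g\in\G^N$ and $\ep>0$, let $x^\ep(g)$ be the outcome of $f$ at the profile $(u+\ep g_i)_{i\in I}$, and put
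\[
e_i^\ep(g)=(u\cdot x_i^\ep(g)-v)/\ep.
\]
By the definition of $v$, $\sum_ie_i^\ep(g)\le0$.

\emph{Step 1: small transfers are feasible.} The map $x\mapsto(u\cdot x_i-v)_{i\in I}$ sends $F$ onto a convex, permutation-invariant subset of the hyperplane of zero-sum vectors. Since $F\neq F^0$, this subset contains a nonzero vector. The permutations of that vector span the hyperplane and average to zero. So the subset contains a ball in the hyperplane, of some radius $\eta>0$, around zero. Take $x^0\in F^0$ and a zero-sum $w$ with $\|w\|\le\eta$. Mixing $x^0$ with a suitable point of $F$, with weight $\|w\|/\eta$ on the latter, yields $x\in F$ with
\begin{equation}\label{eq:transfer}
u\cdot x_i=v+w_i\ \text{ for all }i,\qquad\|x-x^0\|=O(\|w\|).
\end{equation}

\emph{Step 2: the numbers $e_i^\ep(g)$ are bounded, uniformly in $g$ and in small $\ep$.} If $f$ guarantees fair shares, comparison with $(y,\dots,y)$ gives $e_i^\ep\ge-2$. Hence $e_i^\ep\le2N$.

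If $f$ treats equals equally, we use induction on the number $k$ of agents with $g_i\ne0$. Let $K$ be a bound for all smaller $k$, with $K=0$ when $k=0$. For an agent with $g_i\ne0$, the two incentive constraints between $u$ and $u+\ep g_i$ give $|e_i^\ep(g)-e_i^\ep(0,g_{-i})|\le2$. So $|e_i^\ep(g)|\le K+2$. If $k<N$, the other agents share a common value $e$, and $e\le N(K+2)$ because the sum is nonpositive. Apply~\eqref{eq:transfer} with $w_i=(K+5)\ep$ for each of the $k$ agents, and with the total charged equally to the others. The $k$ agents are strictly better off than at $x^\ep(g)$, and each of the others obtains at least $v-N(K+5)\ep$. Weak efficiency therefore requires $e\ge-N(K+5)$.

\emph{Step 3: the limit maximizes welfare.} By a diagonal argument, there is a sequence $\ep\to0$ along which $x^\ep(g)\to x(g)$ and $e_i^\ep(g)\to e_i(g)$ for all $g\in\G^N$. Step 2 implies $x(g)\in F^0$. Let $U_i(g)=e_i(g)+g_i(x_i(g))$. This is the limit of the utility of agent $i$, net of $v$ and divided by $\ep$. We have
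\begin{equation}\label{eq:sum}
\sum_iU_i(g)\le\sum_ig_i(x_i(g))\le W(g).
\end{equation}
Suppose that $\sum_iU_i(g)<W(g)$, and let $x^0\in F^0$ attain $W(g)$. There is a zero-sum vector $m$ with $m_i+g_i(x_i^0)>U_i(g)$ for all $i$. Apply~\eqref{eq:transfer} with $w=\ep m$. By continuity of the $g_i$, the resulting assignment makes all agents strictly better off than $x^\ep(g)$ far enough along the sequence. This contradicts weak efficiency. So both inequalities in~\eqref{eq:sum} are equalities.

\emph{Step 4: $U_i-W$ does not depend on $g_i$.} Fix $g_{-i}$ and omit it from the notation. For $h,h'\in\G$,
\[
U_i(h')-U_i(h)\ge(h'-h)(x_i(h)),\qquad W(h')-W(h)\ge(h'-h)(x_i(h)).
\]
The first inequality is the limit of an incentive constraint. The second holds because $x(h)$ attains $W(h)$ and lies in $F^0$. Let $h^r=h+\frac rM(h'-h)$ and $a_r=(h'-h)(x_i(h^r))$ for $r=0,\dots,M$. Applying the inequalities in both directions shows that the increments of $U_i$ and of $W$ from $h^r$ to $h^{r+1}$ both lie in $[a_r/M,\,a_{r+1}/M]$. Hence $U_i-W$ changes by at most $(a_M-a_0)/M\le4/M$ between $h$ and $h'$. Since $M$ is arbitrary, it does not change.

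By Step 4, the alternating sum of $U_i-W$ over the profiles $g^S$ is zero for each $i$. By Step 3, $\sum_i(U_i-W)=(1-N)W$. Since $N\ge2$, equation~\eqref{eq:alternating} follows.
\end{proof}

\subsection{Failure of (b): the concave domain}

Let $G$ be a face of $Y$ with $\dim G\le d-2$, and let $y\in G\cap\ri X$. The normal cone of $Y$ at $G$ has dimension at least two, so some $u\ne0$ exposes $G$. Then $F=\{x\in X^N:\bar x\in G\}$. Moving two agents away from $y$ in opposite directions shows that $F\ne F^0$.

Since $\dim G<d-1$, there is a vector $z$ that is orthogonal to $u$ and not parallel to $G$. Scale it so that $y\pm z\in X$. Let $\tau$ be an affine function that vanishes on $G$ and has $\tau(y+z)=1$. Then $\sum_i\tau(x_i)=0$ on $F^0$.

Consider the utilities $-|\tau-\pi_i|$, with $\pi_1\in\{0,1\}$ and $\pi_i\in\{0,-1\}$ for $i\ne1$. Let $n$ be the number of agents with $\pi_i=-1$. We claim that $W=-|\pi_1-n|$. The triangle inequality shows that $W$ is no larger. If $\pi_1=1$ and $n\ge1$, the bound is attained by giving $y+z$ to agent 1, $y-z/n$ to each of the $n$ agents, and $y$ to the rest. Otherwise it is attained by giving $y$ to everyone.

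Thus raising $\pi_1$ from $0$ to $1$ changes $W$ by $-1$ if $n=0$, and by $+1$ if $n\ge1$. Since $\sum_n(-1)^n\binom{N-1}n=0$, the sum in~\eqref{eq:alternating} equals $2$. By Lemma~\ref{lem:alternating}, both (c) and (d) fail.

\subsection{Failure of (b): the expected-utility domain}

We first reduce the problem to two cases.

\begin{lemma}\label{lem:cases}
If $X=\Delta(O)$ and (b) fails, then $Y$ has a vertex whose support has at least three elements, or an edge whose endpoints have disjoint supports with two elements each.
\end{lemma}

\begin{proof}
For a nonempty face $G$ of $Y$, let $\chi(G)=|\supp G|-1-\dim G$. Since (b) fails, some face has $\chi\ge2$. Let $G$ be a minimal such face, and write $\chi=\chi(G)$. If $G$ is a vertex, we are done.

Otherwise, each facet $G'$ of $G$ has $\chi(G')\le1$, which means that $\supp G\setminus\supp G'$ has at least $\chi$ elements. These sets are disjoint for distinct facets, because a coordinate that does not vanish on $G$ vanishes on at most one facet of $G$. There are at least $\dim G+1$ facets, so
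\[
\chi\cdot(\dim G+1)\le|\supp G|=\chi+\dim G+1.
\]
This forces $\chi=2$, $\dim G=1$ and $|\supp G|=4$. The two endpoints of $G$ then omit disjoint pairs of outcomes.
\end{proof}

In each case we find $u$ and utilities $g_i^0,g_i^1$ that violate~\eqref{eq:alternating}.

\subsubsection*{Case 1: a vertex $y$ whose support has at least three elements} The vectors $u$ that expose $y$ form a nonempty open set. Choose a nonempty open subset $A$ on which $u$ induces a fixed strict ranking of $O$. For $u\in A$ we have $F=\{x\in\Delta(O)^N:\bar x=y\}$ and $v=u\cdot y$. Moving two agents away from $y$ in opposite directions shows that $F\ne F^0$. From now on, outcomes range over the support of $y$. Let $b$ be an outcome that is neither best nor worst in the support.

Take $g_i^0=0$ and $g_i^1(z)=z_b$. For $|S|=k$, put $\ta=k/N$. The possible values of $\xi=\frac1N\sum_{i\in S}x_i$ on $F^0$ are the vectors with
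\[
0\le\xi\le y,\qquad\one\cdot\xi=\ta,\qquad u\cdot\xi=\ta v.
\]
Indeed, any such $\xi$ can be divided equally within $S$, and $y-\xi$ equally outside $S$. So $W(g^S)/N$ is the largest such $\xi_b$. By linear programming duality, it equals $\ta y_b+m(\ta)$, where
\[
m(\ta)=\min_{\la,\mu\in\Re}\ \sum_oy_o\big[(1-\ta)r_o^++\ta r_o^-\big],\qquad r_o=\one_{\{o=b\}}-\la u_o-\mu,
\]
and $r^+$ and $r^-$ denote positive and negative parts. Note that $m(0)=m(1)=0$.

For $0<\ta<1$ the objective is convex, piecewise linear and coercive in $(\la,\mu)$. Its minimum is thus attained at a point where two of the $r_o$ vanish. If neither of the two outcomes is $b$, then $\la=\mu=0$ and the value is
\[
m_*(\ta)=(1-\ta)y_b.
\]
If they are $b$ and $o$, then $r_{o'}=-(u_{o'}-u_o)/(u_b-u_o)$ for $o'\ne b$, and the value is
\[
m_o(\ta)=\frac{\ta P_o+(1-\ta)Q_o}{|u_b-u_o|}.
\]
Here $P_o$ is the sum of $y_{o'}|u_{o'}-u_o|$ over the outcomes $o'\ne b$ that are ranked on the same side of $o$ as $b$, and $Q_o$ is the same sum over the opposite side. On $A$, both are linear forms in $u$ that do not involve $u_b$. By the choice of $b$, there is an outcome $o'$ such that $b$ is ranked strictly between $o$ and $o'$. Hence $P_o>0$, and $u_{o'}$ appears in $P_o$ but not in $Q_o$.

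Thus $m$ is the least of the candidates $m_*$ and $m_o$, $o\ne b$. For fixed $\ta\in(0,1)$, these are distinct rational functions of $u$: as functions of $u_b$, one is constant and the others have distinct poles. Shrinking $A$, we may assume that for each $k=1,\dots,N-1$ the least candidate at $\ta=k/N$ is unique and is the same throughout $A$. Let $J_*$ and $J_o$ be the sets of $k$ for which $m_*$ and $m_o$ are least. The candidates are affine in $\ta$, so these sets are intervals of integers. Moreover, $m_*$ is the least candidate at $\ta=1$. So $J_*$ contains $N-1$ if it is nonempty.

The linear term $\ta y_b$ contributes nothing to~\eqref{eq:alternating}, because $N\ge2$. Dividing that equation by $N$, we get
\begin{equation}\label{eq:rational}
y_b\sum_{k\in J_*}(-1)^k\binom{N-1}k+\sum_{o\ne b}\frac{R_o}{|u_b-u_o|}=0,
\end{equation}
where
\[
R_o=P_o\sum_{k\in J_o}(-1)^k\binom{N-1}{k-1}+Q_o\sum_{k\in J_o}(-1)^k\binom{N-1}k.
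\]
Suppose that~\eqref{eq:rational} holds throughout $A$. As functions of $u_b$, the constant $1$ and the functions $1/(u_b-u_o)$ are linearly independent on any interval. So the first term of~\eqref{eq:rational} is zero, and every linear form $R_o$ is zero. Now use the identity
\[
\sum_{k=0}^{j-1}(-1)^k\binom{N-1}k=(-1)^{j-1}\binom{N-2}{j-1}\ne0\qquad(1\le j\le N-1).
\]
If $J_*=\{j,\dots,N-1\}$ is nonempty, it shows that the first term of~\eqref{eq:rational} is nonzero, since the full alternating sum of the $\binom{N-1}k$ vanishes. If $J_*$ is empty, then $J_o=\{1,\dots,j\}$ for some $o$ and $j$. The identity then shows that the coefficient of $P_o$ in $R_o$ is nonzero, so $u_{o'}$ appears in $R_o$. Either way we have a contradiction. Hence~\eqref{eq:alternating} fails for some $u\in A$.

\subsubsection*{Case 2: an edge $G=[y^1,y^2]$, with supports $\{a,a'\}$ and $\{b,b'\}$} The vectors that expose $G$ form a nonempty open subset of the hyperplane $u\cdot y^1=u\cdot y^2$. Choose one with distinct entries, and subtract a constant so that $v=0$. After relabeling, $u_a>0>u_{a'}$ and $u_b>0>u_{b'}$. Here $F=\{x\in\Delta(O)^N:\bar x\in G\}$, and $F\ne F^0$ as before. Let
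\[
Z=\{z\in\Delta(\{a,a',b,b'\}):u\cdot z=0\},\qquad\tau(z)=u_az_a+u_{a'}z_{a'}.
\]
Then $F^0=\{x\in Z^N:\sum_i\tau(x_i)=0\}$. The vertices of $Z$ are $y^1$, $y^2$, a lottery $z^+$ over $\{a,b'\}$, and a lottery $z^-$ over $\{a',b\}$. Write $\tau(z^+)=s>0$ and $\tau(z^-)=-t<0$. Exchanging the two pairs of outcomes if necessary, we may assume that $s\le t$.

Let $h(z)=u_bz_b-u_{b'}z_{b'}$. On $Z$ we have $\tau(z)=-(u_bz_b+u_{b'}z_{b'})$. So $h\ge|\tau|$ on $Z$, with equality on the segments $[y^1,z^+]$ and $[y^1,z^-]$. Consider the linear utilities $g_i=-h+\la_i\tau$, with $\la_1\in\{0,3/2\}$ and $\la_i\in\{0,-3/2\}$ for $i\ne1$. Call agent 1 a buyer if $\la_1=3/2$, and call $i$ a seller if $\la_i=-3/2$. For every $x\in F^0$ and every real $\mu$,
\[
\sum_ig_i(x_i)\le\sum_i\big[-|\tau(x_i)|+(\la_i+\mu)\tau(x_i)\big].
\]
If there is no buyer, take $\mu=3/4$. If there is no seller, take $\mu=-3/4$. In both situations every term is nonpositive, and giving $y^1$ to everyone shows that $W=0$.

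If there are a buyer and a seller, take $\mu=1/2$. The buyer's term is at most $s$ and the others are nonpositive. The value $s$ is attained by giving $z^+$ to the buyer, the point of $[y^1,z^-]$ with $\tau=-s$ to one seller, and $y^1$ to the rest. So $W=s$ if there are a buyer and a seller, and $W=0$ otherwise. The sum in~\eqref{eq:alternating} equals $s\ne0$.

In both cases Lemma~\ref{lem:alternating} shows that (c) and (d) fail. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Proposition~\ref{prop:expost}]
Let $Ny$ be the vertex, and let $u$ expose it. By invariance, $D$ contains every deterministic assignment with count vector $Ny$, and $F$ is the convex hull of these assignments. Transportation polytopes with integer margins have integer vertices, so $F=\{x\in\Delta(O)^N:\bar x=y\}$. Lemma~\ref{lem:alternating} and the argument of Case 1 apply without change.
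\end{proof}

\section{Proof of Theorem~\ref{thm:diverse}}

Utilities are linear and $\C$ is a polytope, so the efficient assignment $x$ maximizes $\sum_i\la_iu_i\cdot x_i$ on $\C$ for some strictly positive weights $\la_i$. By linear programming duality there is $\pi\in\Re^O$ such that $\bar x$ maximizes $\pi\cdot y$ on $Y$, and each $x_i$ maximizes $(\la_iu_i-\pi)\cdot z$ on $\Delta(O)$. In particular,
\begin{equation}\label{eq:support}
\pi\cdot z\le\pi\cdot x_i\quad\text{implies}\quad u_i\cdot z\le u_i\cdot x_i.
\end{equation}
If $\pi$ is constant, every agent has a favorite lottery, and we take $p=0$ and $B=0$. Otherwise normalize $\pi$ so that its least entry is $0$ and its greatest is $1$. This preserves~\eqref{eq:support} and the optimality of $\bar x$. Let
\[
M=\max_i\pi\cdot x_i,\qquad p(z)=\pi\cdot(z-\bar x),\qquad B=M-\pi\cdot\bar x.
\]
The budget set is $\{z:\pi\cdot z\le M\}$, and it contains every $x_i$. Note that $M\ge\max_{y\in Y}\pi\cdot y\ge\sigma$.

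Let $\rho=\delta+\ep$. If $4\rho>\sigma$, the claimed error exceeds $1$ and there is nothing to prove. So assume that $\gamma=2\sqrt{\sigma\rho}\le\sigma$. Fix an agent $i$ and a lottery $z$ with $\pi\cdot z\le M-\gamma$. Define the continuous function
\[
\psi(s)=\max_{k\in I}\ (u_i+s\pi)\cdot(x_k-z),\qquad s\ge0.
\]
We claim that
\begin{equation}\label{eq:psi}
\psi(0)\ge-4\rho(1+1/\gamma).
\end{equation}
Suppose that $\psi(0)=-e<0$. Considering an agent who spends $M$ shows that $\psi(1/\gamma)\ge0$. So $\psi(s)=-e/2$ for some $s\in(0,1/\gamma)$. By diversity, some $u_j$ is within $\delta$ of $(u_i+s\pi)/(1+s)$. Let $\eta=(1+s)(2\delta+\ep)$. Since $x$ is $\ep$-envy-free,
\[
-e/2-\eta\ \le\ (u_i+s\pi)\cdot(x_j-z)\ \le\ -e/2.
\]
If $\pi\cdot x_j\ge\pi\cdot z$, then~\eqref{eq:support} for agent $j$ shows that the middle term is at least $-\eta$. If $\pi\cdot x_j<\pi\cdot z$, the middle term is at most $u_i\cdot(x_j-z)\le-e$. In both cases $e\le2\eta$, which proves~\eqref{eq:psi}.

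By~\eqref{eq:psi} and $\ep$-envy-freeness, $u_i\cdot x_i\ge u_i\cdot z-4\rho(1+1/\gamma)-\ep$. Finally, take any lottery in the budget set, and mix it with weight $\gamma/M$ on an outcome with $\pi_o=0$. The mixture has $\pi\cdot z\le M-\gamma$, and the utility of $i$ falls by at most $\gamma/\sigma$. The total error is at most
\[
\frac\gamma\sigma+\frac{4\rho}\gamma+5\rho=4\sqrt{\rho/\sigma}+5\rho\le9\sqrt{\rho/\sigma}.
\]
This proves the theorem. \qed

\end{document}
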